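\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}
\DontPrintSemicolon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\DeclareMathOperator*{\opt}{opt}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\val}{val}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\Step}{\textnormal{\textsc{Step}}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Beating Value Iteration for Energy Games\\ and Mean-Payoff Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the time needed to solve energy games and mean-payoff games. Both are played by two players on a directed graph with $n$ vertices, $m$ edges, and integer weights of absolute value at most $W$. Polynomial-time algorithms were found in 2026, but their exponents are so large that value iteration has remained the fastest known method unless the weights are huge. It solves energy games in $O(mnW)$ time and mean-payoff games in $O(mn^2W)$ time.

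We give three new algorithms. The first computes all values and optimal strategies of an arbitrary mean-payoff game in $O(mn^{1.998}W^{0.998}\log(nW))$ time. This is polynomially faster than value iteration for every density and every $W$. The second solves an arbitrary energy game in $O(n^{2.998}W^{0.998})$ time, so energy games with bounded weights can be solved in truly subcubic time. Both algorithms are deterministic, use no fast matrix multiplication, and come from one acceleration scheme. The third algorithm is randomized. It solves energy games without negative cycles in near-linear time, which answers a question of Forster, Skarlatos, and de~Vos.
\end{abstract}

\section{Introduction}
Energy games and mean-payoff games are the basic models of a controller that manages a resource against a hostile environment~\cite{EM79,CdAHS03,BFL08}. Two players, Alice and Bob, push a token along the edges of a weighted directed graph, and the owner of the current vertex picks the next edge. In an \emph{energy game}, the weights are added to a counter that Alice must keep nonnegative. We ask for the least initial energy that she needs at each vertex. In a \emph{mean-payoff game}, Alice maximizes and Bob minimizes the long-run average weight. We ask for the value of each vertex and for optimal strategies.

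For decades the main question was whether these games can be solved in polynomial time. It was recently answered in the affirmative~\cite{Ope26b}. The question of how \emph{fast} they can be solved is still wide open, even for weights in $\{-1,0,1\}$. For small weights the best general bounds come from value iteration, and faster algorithms were known only for restricted game graphs. In this paper we improve on value iteration without restricting the game graph.

\paragraph{Energy Games.}
The value iteration algorithm of Brim, Chaloupka, Doyen, Gentilini, and Raskin~\cite{BCD11} takes $O(mnW)$ time, which is $O(n^3W)$ on dense graphs. Chatterjee, Henzinger, Krinninger, and Nanongkai~\cite{CHKN14} obtained better bounds under assumptions on the weights. Forster, Skarlatos, and de~Vos~\cite{FSV23} considered three other special cases. They achieved $\tilde O(n^\omega W^\omega)$ time when Alice owns all vertices, where $\omega$ is the exponent of matrix multiplication. They also achieved near-linear time when Bob owns all vertices, and $O(mn)$ time when there is no negative cycle. They asked whether the last bound can be improved.

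\paragraph{Mean-Payoff Games.}
Zwick and Paterson~\cite{ZP96} computed all values in $O(mn^3W)$ time. Brim et al.~\cite{BCD11} lowered this to $O(mn^2W\log(nW))$, and Comin and Rizzi~\cite{CR17} removed the logarithm. The extra factor $n$ over energy games arises because the values are fractions with denominators up to $n$.

\paragraph{Polynomial-Time Algorithms.}
In 2026, quasipolynomial algorithms were given by OpenAI~\cite{Ope26a} and by Soleymani and Farina~\cite{SF26}. OpenAI~\cite{Ope26b} also gave a strongly polynomial algorithm; Fearnley~\cite{Fea26} explains its core. The exponents are large. Building on work of Hajiaghayi and Mittal, Comin~\cite{Com26} reports $O(m+n^{58.70})$ operations for mean-payoff games, and $O(m+n^{40}(d+1))$ for the special case of parity games with $d$ priorities. To our knowledge, $O(mnW)$ and $O(mn^2W)$ are still the best bounds for, say, $W\le n^{10}$.

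\subsection{Our Results and Techniques}

\paragraph{Energy Games.}
Our first result breaks the cubic bound for general energy games.

\begin{theorem}\label{thm:energy}
The minimum initial energies of all vertices of an energy game can be computed deterministically in $O(n^{2.998}W^{0.998})$ time.
\end{theorem}

This improves on $O(mnW)$ when $m$ exceeds $n^2/(nW)^{0.002}$. We know of no earlier truly subcubic bound, even for $W=1$.

\paragraph{Mean-Payoff Games.}
For mean-payoff games, the improvement holds at every density.

\begin{theorem}\label{thm:mpg}
The values of all vertices of a mean-payoff game, and optimal positional strategies for both players, can be computed deterministically in $O(mn^{1.998}W^{0.998}\log(nW))$ time.
\end{theorem}

\paragraph{Accelerating Value Iteration.}
In both problems we look for a fixed point $a$, and we hold an estimate $y$. At a cost proportional to $L$, value iteration moves each coordinate of $y$ by at most $L$ and reduces the largest error by $L$. Only coordinates whose error is close to the largest have to move in the right direction, but we do not know which coordinates these are.

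We show that such a step becomes cheaper if we can predict the direction of all but $k$ of these coordinates. For energy games, the graph can then be pruned to $O(nk)$ edges. For mean-payoff games, denominators of size $O(k)$ can replace denominators of size $n$.

We predict that each coordinate will continue in the direction in which it last moved. We cannot detect a bad prediction, and a bad prediction may increase the error. However, a coordinate that moves the wrong way uses up part of the margin between its own error and the largest error. A potential argument on these margins shows that bad predictions are rare. This saves a small constant factor. Saving it at every scale gives a polynomial factor.

Several ingredients have precedents. Recursing on a bound for the size of a hidden set goes back to Parys~\cite{Par19}. Weighting the extreme coordinates and reweighting them by earlier answers is central to~\cite{Ope26a,Ope26b,SF26}. In particular, we claim no novelty for keeping two weights per coordinate whose product grows. Our pruning rule is modeled on that of Chatterjee and Henzinger~\cite{CH14} for B\"uchi games. We keep the estimate inside the polyhedron used by Kozachinskiy~\cite{Koz21}, and fixed points restricted to a box also appear in~\cite{LXF26}. The new parts are the two cheap steps and a recursion whose overhead is smaller than what they save.

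\paragraph{No Negative Cycles.}
Finally, a separate and simpler argument answers the question of~\cite{FSV23}.

\begin{theorem}\label{thm:noneg}
If the game graph has no negative cycle, all minimum initial energies can be computed by a Las Vegas algorithm that takes $O(m\log^2 n\log(nW)\log\log n)$ time with high probability.
\end{theorem}

The proof combines Johnson's potentials~\cite{Joh77} with the two-player version of Dijkstra's algorithm due to Khachiyan, Gurvich, and Zhao~\cite{KGZ06}.

\paragraph{Structure of the paper.}
Section~\ref{sec:prelim} contains definitions and basic facts. Section~\ref{sec:accel} develops the acceleration scheme. We apply it to energy games in Section~\ref{sec:energy} and to mean-payoff games in Section~\ref{sec:mpg}. Section~\ref{sec:noneg} treats graphs without negative cycles.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We fix $\theta=0.998$. Vectors are compared coordinatewise, $\norm{\cdot}$ is the maximum norm, and $x+t$ adds the number $t$ to every coordinate of $x$. We write $\clip_{[\alpha,\beta]}(z)=\max\{\alpha,\min\{\beta,z\}\}$, and apply this coordinatewise to vectors. Running times count arithmetic operations and comparisons. All numbers in our algorithms have $O(\log^2(nW))$ bits.

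\paragraph{Games.}
A \emph{game graph} $G=(V,E,w)$ is a directed graph without parallel edges in which every vertex has an outgoing edge and belongs to Alice or Bob. The input weights are integers in $[-W,W]$, where $W\ge1$. We write $e^*(v)\in[0,\infty]$ for the minimum initial energy of $v$, and $\val(v)$ for its mean-payoff value. Let $\opt$ stand for $\min$ at Alice's vertices and for $\max$ at Bob's. A \emph{progress measure} is a function $e\colon V\to[0,\infty]$ with
\[
e(v)\ge\opt_{(v,u)\in E}\bigl(e(u)-w(v,u)\bigr)\qquad\text{for all }v\in V.
\]
We use the following standard facts~\cite{EM79,BFL08,BCD11}. By scaling, they hold for rational weights too.
\begin{itemize}
\item[(F1)] The function $e^*$ is the least progress measure, and its finite values are at most $(n-1)W$. Choosing an edge that minimizes $e^*(u)-w(v,u)$ at each vertex of Alice gives a positional strategy that wins from every $v$ with initial energy $e^*(v)$.
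\item[(F2)] Each $\val(v)$ is the mean weight of a simple cycle. We have $\val(v)\ge\lambda$ if and only if $v$ has finite minimum initial energy for the weights $w-\lambda$.
\item[(F3)] Both players have optimal positional strategies in the mean-payoff game, and their edges preserve $\val$. No edge leaving a vertex of Bob decreases $\val$.
\end{itemize}
A \emph{value class} is the set of all vertices with a given value. By (F3), any union of value classes induces a game graph with unchanged values.

\paragraph{Min-Max Maps.}
A \emph{min-max map} on a finite set $I$ of variables is a map $f\colon\R^I\to\R^I$ of the form
\[
f_i(x)=\clip_{[\alpha_i,\beta_i]}\Bigl(\opt_{j\in J_i}(x_j+c_{ij})\Bigr),
\]
with rational data. Each $i$ is either a min variable or a max variable, which determines $\opt$. The expressions $x_j+c_{ij}$ are the \emph{terms} of $i$. An empty minimum is $\infty$ and an empty maximum is $-\infty$. Such a map is monotone, and $f(x+\tau)\le f(x)+\tau$ for $\tau\ge0$. Iterating $f$ from $\alpha$ reaches its least fixed point, which lies below every $x$ with $f(x)\le x$.

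The \emph{restriction} of $f$ to a box $[\lo,\hi]$ is the min-max map $g=\clip_{[\lo,\hi]}\circ f$. \emph{Value iteration} for $g$ starts at $x=\lo$. It repeatedly \emph{lifts} a variable $i$ with $g_i(x)>x_i$ by setting $x_i\gets g_i(x)$. Several variables may be lifted simultaneously. When no lift is possible, $x$ is the least fixed point of $g$. The next three lemmas are routine, and we prove them in Appendix~\ref{app}.

\begin{lemma}\label{lem:lift}
Suppose that $f$ has $N$ variables and $M$ terms, that all data of $f$ and of the box lie in $\frac1q\Z$, and that $\hi-\lo\le\Delta$. Then any sequence of lifts can be performed in total time $O(N+M(1+q\Delta))$, while maintaining the list of variables that can be lifted.
\end{lemma}

\begin{lemma}\label{lem:box}
Let $a$ be the least fixed point of $f$, let $\tau\ge0$, and suppose that $\lo\le a+\tau$ and $\hi\ge a-\tau$. Then the least fixed point $x$ of the restriction of $f$ to $[\lo,\hi]$ satisfies $\norm{a-x}\le\tau$.
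\end{lemma}

Consider a game graph with at most $n$ vertices and rational weights in $[-W,W]$. Its \emph{game map} is
\[
F_v(x)=\clip_{[0,2nW]}\Bigl(\opt_{(v,u)\in E}\bigl(x_u-w(v,u)\bigr)\Bigr).
\]

\begin{lemma}\label{lem:trunc}
Let $a$ be the least fixed point of the game map. If $e^*(v)$ is finite, then $a_v=e^*(v)\le(n-1)W$. Otherwise $a_v>nW$.
\end{lemma}

\section{Accelerating Value Iteration}\label{sec:accel}
This section does not refer to games. We search for an unknown vector $a\in\R^I$, where $|I|=N$. We are given a set of \emph{constraints} $(i,j,h)$, with $i,j\in I$ and $h\in\Z$, such that $a_j-a_i\ge h$. The \emph{slack} of this constraint at $y$ is $y_j-y_i-h$. An integer vector is \emph{feasible} if all its slacks are nonnegative. Feasible vectors are closed under adding an integer to all coordinates, and under coordinatewise minimum and maximum.

\subsection{Requests}
A \emph{slot} is a pair $(i,s)$ with $i\in I$ and $s\in\{+1,-1\}$. Its \emph{depth} for an estimate $y$ and a radius $t$ is
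\[
t-s(a_i-y_i).
\]
All depths are nonnegative exactly when $\norm{a-y}\le t$. A small depth of $(i,s)$ means that $y_i$ has to move in direction $s$ if the radius is to shrink.

A \emph{request} is a tuple $(y,L,\mu,k)$. Here $y$ is feasible, $L\ge1$ is a power of two, $\mu$ assigns a positive \emph{mass} to every slot, and $0<k\le2N$. We require that
\begin{equation}\label{eq:product}
\mu(i,-1)\,\mu(j,+1)\ge 1/k^2\qquad\text{for every constraint $(i,j,h)$ of slack less than $3L$ at $y$.}
\end{equation}
A radius $t$ is \emph{safe} for the request if
\[
t\ge2L,\qquad \norm{a-y}\le t,\qquad\text{and the slots of depth less than $4L$ have total mass at most $1$.}
\]
An \emph{answer} is a feasible vector $x$ such that $\norm{x-y}\le L$, and such that $\norm{a-x}\le t-L$ for every safe radius $t$. A request may have no safe radius, and the algorithm never learns whether it has one.

A slot is \emph{heavy} if its mass is at least $1/k$. We use masses in two ways. By~\eqref{eq:product}, every constraint of small slack has a heavy slot. For a safe radius, at most $k$ heavy slots have depth less than $4L$.

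The goal of this section is the following theorem.

\begin{theorem}\label{thm:accel}
Let $B\ge N$ and $D\ge1$. Given a feasible $y$ with $\norm{a-y}\le D$, we can compute an integer vector within distance $1$ of $a$
\begin{itemize}
\item[(a)] in $O(BD^\theta)$ time, if every request with $kL<2^{15}N$ can be answered in $O(B)$ time;
\item[(b)] in $O(BND^\theta)$ time, if every request can be answered in $O(B(1+\lfloor k\rfloor L))$ time.
\end{itemize}
\end{theorem}

We first note that a step which moves too far can be shortened.

\begin{observation}\label{obs:clip}
If $\norm{a-y}\le t$ and $\norm{a-z}\le t-L$, then $x=\clip_{[y-L,y+L]}(z)$ satisfies $\norm{a-x}\le t-L$.
\end{observation}
\begin{proof}
If $z_i>y_i+L$, then $a_i-(t-L)\le y_i+L=x_i<z_i\le a_i+(t-L)$. The case $z_i<y_i-L$ is symmetric. Otherwise $x_i=z_i$.
\end{proof}

\subsection{The Recursive Algorithm}
Suppose that we can directly answer a class of \emph{base requests}, which includes all requests with $L<2^{14}$. Algorithm~\ref{alg:step} answers the others. In each round it makes a long call with the given masses. It then makes slots that moved in their own direction lighter, and slots that moved against it heavier. With these masses it makes a short call for a smaller $k$.

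\begin{algorithm}[ht]
\caption{$\Step(y,L,\mu,k)$}\label{alg:step}
\lIf{$(y,L,\mu,k)$ is a base request}{answer it directly and return}
$\ell\gets L/2^{14}$ and $z\gets y$\;
\For{$967$ rounds}{
  $z'\gets\Step(z,16\ell,\mu,k)$\tcp*[r]{long call}
  \ForEach{slot $(i,s)$}{
    $b(i,s)\gets 1-s(z'_i-z_i)/(16\ell)$\;
    $\mu'(i,s)\gets\mu(i,s)\cdot\bigl(\frac12+\frac94\,b(i,s)\bigr)$\;
  }
  $z\gets\Step(z',\ell,\mu',\frac23k)$\tcp*[r]{short call}
}
\Return $\clip_{[y-L,y+L]}(z)$\;
\end{algorithm}

\begin{lemma}\label{lem:correct}
Algorithm~\ref{alg:step} returns an answer to every request.
\end{lemma}
\begin{proof}
We use induction on $L$, and consider a request that is not a base request. The step lengths of its recursive calls add up to $R=967\cdot17\ell=16439\ell<1.01L$.

\textbf{Claim 1.} \emph{All recursive calls are requests. The output is feasible and within distance $L$ of $y$.}

We go through the calls in order. By induction, the current vector is feasible and within distance $R$ of $y$. So a constraint whose current slack is less than $48\ell$ has slack less than $48\ell+2R<3L$ at $y$. Hence it satisfies the inequality in~\eqref{eq:product} for $\mu$ and $k$, and the long call is a request. Its answer satisfies $\norm{z'-z}\le16\ell$, so $0\le b\le2$.

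Now let $(i,j,h)$ have slack less than $3\ell$ at $z'$. Its slack at $z$ is nonnegative, so
\[
b(i,-1)+b(j,+1)=2-\frac{(z'_j-z'_i)-(z_j-z_i)}{16\ell}\ge2-\frac3{16}=\frac{29}{16}.
\]
Therefore
\[
\mu'(i,-1)\,\mu'(j,+1)\ge\frac1{k^2}\Bigl(\frac14+\frac98\cdot\frac{29}{16}\Bigr)=\frac{293}{128k^2}>\frac9{4k^2},
\]
and the short call is a request too. The output is feasible because $z$, $y-L$, and $y+L$ are feasible. This proves the claim.

Fix a safe radius $t$. Let $S$ be the set of slots of depth less than $4L$ for $(y,t)$, so that $\mu(S)\le1$. For the analysis we maintain a current radius $\rho$, initially $t$, and we measure depths for the current vector and $\rho$. We update $\rho$ as follows.
\begin{itemize}
\item A long call decreases $\rho$ by $16\ell$.
\item After the long call, let $U$ be the set of slots of depth less than $4\ell$. The round is \emph{good} if $\mu'(U)\le1$, and \emph{bad} otherwise.
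\item The short call decreases $\rho$ by $\ell$ in a good round, and increases it by $\ell$ in a bad round.
\end{itemize}

\textbf{Claim 2.} \emph{At all times, every slot of depth less than $64\ell$ belongs to $S$, and the current vector is within distance $\rho$ of $a$.}

The radius drops by at most $R$ in total, and the vector moves by at most $R$. So no depth drops by more than $2R$. Since $64\ell+2R<4L$, the first statement follows. Also $\rho\ge2L-R\ge32\ell$. Suppose that the second statement holds before a call. Then $\rho$ is safe for that call if it is a long call, or the short call of a good round. In these cases the statement is preserved by induction. The short call of a bad round moves the vector by at most $\ell$, which the increase of $\rho$ covers.

\textbf{Claim 3.} \emph{At most $23$ rounds are bad.}

Consider the potential
\[
\Psi=\sum_{\sigma\in S}\mu(\sigma)\cdot\min\{\operatorname{depth}(\sigma),36\ell\}.
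\]
By Claim~2, $0\le\Psi\le36\ell$. A long call decreases the depth of each slot $\sigma$ by exactly $16\ell\,b(\sigma)\ge0$. The short call of a good round increases no depth. So $\Psi$ does not increase in a good round.

Consider a bad round. Since $U\subseteq S$, we have
\[
1<\mu'(U)\le\frac12+\frac94\sum_{\sigma\in U}\mu(\sigma)b(\sigma),
\qquad\text{and so}\qquad \sum_{\sigma\in U}\mu(\sigma)b(\sigma)>\frac29.
\]
Before the long call, each slot of $U$ had depth less than $4\ell+32\ell=36\ell$. Hence its whole loss of depth counts in $\Psi$, and the long call decreases $\Psi$ by more than $32\ell/9$. The short call increases each depth, and therefore $\Psi$, by at most $2\ell$. So a bad round decreases $\Psi$ by more than $14\ell/9$. The claim follows from $36\cdot9/14<24$.

By Claim~3, the final radius is at most $t-16439\ell+46\ell<t-16384\ell=t-L$. Claim~2 and Observation~\ref{obs:clip} show that the output is within distance $t-L$ of $a$.
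\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:accel}]
Give every slot mass $1/(2N)$ and set $k=2N$. Let $L_0\ge1$ be the least power of two with $2L_0\ge D$. For $L=L_0,L_0/2,\dots,1$, replace $y$ by $\Step(y,L,\mu,k)$. The radius $2L$ is safe for each of these calls, so in the end $\norm{a-y}\le1$.

For the running time, note that
\begin{equation}\label{eq:gain}
967\bigl(1024^{-\theta}+24576^{-\theta}\bigr)\le\frac{967}{1024}\cdot1.014+\frac{967}{24576}\cdot1.021<1.
\end{equation}
A long call divides $kL$ by $1024$, and a short call divides it by $24576$. So the sum of $(kL)^\theta$ over the children of a call is at most its own $(kL)^\theta$. The same holds for $kL^\theta$, because $\frac23\le(\frac23)^\theta$. Summing over all base requests of the whole run gives
\[
\sum(kL)^\theta=O\bigl((ND)^\theta\bigr)\qquad\text{and}\qquad\sum kL^\theta=O(ND^\theta).
\]
There are fewer other calls than base requests, and each takes $O(N)$ time apart from its recursive calls.

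For (a), the base requests are those with $kL<2^{15}N$. As $k\le2N$, they include all requests with $L<2^{14}$. Every request that occurs has $kL\ge N$, since $2^{15}>24576$. So there are $O(D^\theta)$ base requests.

For (b), the base requests are those with $L<2^{14}$ or $k<1$. Every request that occurs has $k\ge\frac23$. So a base request takes $O(Bk)\le O(BkL^\theta)$ time.
\end{proof}

\section{Energy Games}\label{sec:energy}
In this section we prove Theorem~\ref{thm:energy}. We first rewrite the game map so that every term yields a constraint. We then answer requests by pruning the graph.

\paragraph{A bipartite map.}
Let $D=2nW$. For each vertex $v$ we introduce a max variable $\overline v$, a min variable $\underline v$, and a third variable $v'$. The last is a min variable if $v$ belongs to Alice, and a max variable otherwise. Max variables have the interval $[0,2D]$, and min variables have the interval $[-D,D]$. The terms are as follows, where $(v,u)$ ranges over the edges leaving $v$.
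\begin{center}
\begin{tabular}{l|ccc}
owner of $v$ & terms of $v'$ & term of $\overline v$ & term of $\underline v$\\\hline
Alice & $x_{\overline u}-w(v,u)$ & $x_{v'}$ & $x_{\overline v}$\\
Bob & $x_{\underline u}-w(v,u)$ & $x_{\underline v}$ & $x_{v'}$
\end{tabular}
\end{center}
This defines a min-max map $f$ with $N=3n$ variables. Min variables refer only to max variables, and vice versa. In every fixed point of $f$ we have $x_{\overline v}=x_{\underline v}$ for all $v$, and these numbers form a fixed point of the game map. Conversely, every fixed point of the game map extends to one of $f$. So by Lemma~\ref{lem:trunc}, it suffices to compute the least fixed point $a$ of $f$.

Below, $i$ is always a min variable and $j$ a max variable. At $a$, the terms of $j$ are at most $2D$ and the terms of $i$ are at least $-D$. Hence $a_j$ is at least each term of $j$, and $a_i$ is at most each term of $i$. So a term $x_i+c$ of $j$ gives the constraint $(i,j,c)$, and a term $x_j+c$ of $i$ gives the constraint $(i,j,-c)$. These are the constraints of our search problem.

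\begin{lemma}\label{lem:prune}
Every request can be answered in $O(N^2+NkL)$ time.
\end{lemma}
\begin{proof}
Call a constraint, and the term that it comes from, \emph{tight} if its slack at $y$ is less than $2L$. Two variables are \emph{neighbors} if they share a tight constraint. The algorithm has three steps.
\begin{enumerate}
\item Start from the box $[y-L,y+L]$. \emph{Pin} $j$ to the single value $y_j+L$ if it has more than $k$ neighbors $i$ with $(i,-1)$ heavy. Pin $i$ to $y_i-L$ if it has more than $k$ neighbors $j$ with $(j,+1)$ heavy.
\item Compute the least fixed point $x$ of the restriction of $f$ to the resulting box.
\item For each constraint $(i,j,h)$, set $x_j\gets\max\{x_j,x_i+h\}$. Return $x$.
\end{enumerate}

\textit{Correctness.}
Step~3 changes only max variables, so it makes $x$ feasible. It keeps $x$ within distance $L$ of $y$, because $x_i+h\le y_i+L+h\le y_j+L$.

Let $t$ be safe and let $\tau=t-L$. Then $y-L\le a+\tau$ and $y+L\ge a-\tau$. If $j$ is pinned, it has a neighbor $i$ such that $(i,-1)$ has depth at least $4L$. Their tight constraint gives
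\[
y_j-a_j\le y_i-a_i+2L\le t-2L,
\]
so $y_j+L\le a_j+\tau$. If $i$ is pinned, it has a neighbor $j$ such that $(j,+1)$ has depth at least $4L$. Then $a_i-y_i\le a_j-y_j+2L\le t-2L$, so $y_i-L\ge a_i-\tau$. Hence Lemma~\ref{lem:box} applies, and $\norm{a-x}\le\tau$ after Step~2. Step~3 preserves this, because $x_i+h\le a_i+\tau+h\le a_j+\tau$.

\textit{Running time.}
Steps 1 and 3 take $O(N^2)$ time. Inside the box, a term of $j$ that is not tight is at most $y_j-L$. Likewise, a term of $i$ that is not tight is at least $y_i+L$. So we may delete these terms in Step~2. We may also delete all terms of pinned variables. A term that refers to a pinned variable is constant, so it can be absorbed into the interval of its owner. All of this takes $O(N^2)$ time.

Each remaining term joins two unpinned neighbors $i$ and $j$. By~\eqref{eq:product}, $(i,-1)$ or $(j,+1)$ is heavy. Charge the pair to $j$ in the first case and to $i$ in the second. An unpinned variable is charged at most $k$ pairs, and each pair has at most two terms. So at most $2kN$ terms remain. By Lemma~\ref{lem:lift}, value iteration takes $O(N+NkL)$ time.
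\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Let $y$ be $D$ on the max variables and $0$ on the min variables. This vector is feasible, and $\norm{a-y}\le D$. By Lemma~\ref{lem:prune}, Theorem~\ref{thm:accel}(a) applies with $B=N^2$. In $O(n^2(nW)^\theta)$ time it gives an integer vector $y$ with $\norm{a-y}\le1$. By Lemma~\ref{lem:box} with $\tau=0$, value iteration in $[y-1,y+1]$ then finds $a$. This takes $O(n^2)$ time.
\end{proof}

\section{Mean-Payoff Games}\label{sec:mpg}
In this section we prove Theorem~\ref{thm:mpg}. By (F2), comparing the values with a threshold $\lambda$ is an energy game with weights $w-\lambda$. If $\lambda$ has denominator about $n$, value iteration may advance in steps of about $1/n$.

To answer a request, we replace $\lambda$ by a fraction with denominator $O(k)$. This may reverse the sign of a long cycle. We limit the damage by lifting some vertices only a bounded number of times, in synchronous rounds.

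\subsection{Answering Requests with Small Denominators}
Let $D$ be a positive integer, let $\lambda$ be rational, and let
\[
f_v(x)=\clip_{[0,D]}\Bigl(\opt_{(v,u)\in E}(x_u+c_{vu})\Bigr),\qquad\text{where all }c_{vu}\in\lambda+\Z.
\]
Assume that no simple cycle has $c$-weight zero, and let $a$ be a fixed point of $f$. We use only the trivial constraints $(v,v,0)$. Thus every integer vector is feasible, and in every request each vertex has a heavy slot.

\begin{lemma}\label{lem:denominator}
Every request can be answered in $O(m(1+\lfloor k\rfloor L))$ time.
\end{lemma}
\begin{proof}
Let $\kappa=\lfloor k\rfloor$. Call $v$ \emph{eager} if $(v,-1)$ is heavy, and \emph{lazy} otherwise. For a lazy vertex, $(v,+1)$ is heavy. If $\kappa=0$, then for a safe radius all heavy slots have depth at least $4L$. In this case, returning $y_v+L$ for eager $v$ and $y_v-L$ for lazy $v$ gives an answer. So assume that $\kappa\ge1$.

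Let $Q=11\kappa$. By Dirichlet's approximation theorem, there are integers $p$ and $1\le q\le Q$ such that $\delta=p/q-\lambda$ satisfies $|\delta|\le1/(qQ)$. We find them by trying every $q$. We may assume that $\delta\ge0$. Otherwise we apply the reflection $x\mapsto D-x$, which exchanges $\min$ and $\max$, exchanges the two slots of each vertex, and negates $c$, $\lambda$, and $\delta$. In that case we define eager and lazy vertices after the reflection.

Let $f'$ be the map $f$ with the constants $c'=c+\delta\in\frac1q\Z$. Let $g$ be the restriction of $f'$ to $[y-2L,y+2L]$, and let $T=\kappa(4Lq+1)$. We run value iteration for $g$ with the following schedule.
\begin{enumerate}
\item Lift eager vertices as long as possible. Call the result $x^0$.
\item For $r=1,\dots,T$, first lift all liftable lazy vertices simultaneously, once. Then lift eager vertices as long as possible. Call the result $x^r$.
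\item Round $x^T$ down to an integer vector, clip it to $[y-L,y+L]$, and return it.
\end{enumerate}

\textit{Running time.}
By Lemma~\ref{lem:lift}, this takes $O(mqL+T)$ time. As $\kappa\le2n\le2m$ and $q\le11\kappa$, this is $O(m\kappa L)$.

\textit{Correctness.}
Let $t$ be safe and let $\tau=t-2L\ge0$. Then $y-2L\le a+\tau$ and $y+2L\ge a-\tau$. Call a value $\xi\in[y_v-2L,y_v+2L]$ \emph{low} for $v$ if $\xi<a_v-\tau$, and \emph{high} if $\xi>a_v+\tau$. If $v$ has a low value, then $(v,+1)$ has depth less than $4L$. If $v$ has a high value, then $(v,-1)$ has depth less than $4L$. Consequently, at most $\kappa$ lazy vertices ever have a low value, and at most $\kappa$ eager vertices ever have a high value.

\textbf{Claim 1.} $x^T\ge a-\tau$.

Suppose that $\xi=x^r_v$ is low, where $v$ is eager or $r\ge1$. Let $r'=r$ if $v$ is eager, and $r'=r-1$ if $v$ is lazy. The schedule ensures that $g_v(x^{r'})\le\xi$. Since $\xi<a_v-\tau\le y_v+2L$, we get $f'_v(x^{r'})\le\xi$. In particular, $0\le\xi<a_v\le D$. Removing the clipping to $[0,D]$ gives
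\[
\opt_{(v,u)\in E}(x^{r'}_u+c'_{vu})\le\xi\qquad\text{and}\qquad a_v\le\opt_{(v,u)\in E}(a_u+c_{vu}).
\]
If $\opt=\min$, let $u$ attain the first optimum. If $\opt=\max$, let $u$ attain the second. In both cases,
\begin{equation}\label{eq:low}
x^{r'}_u+c'_{vu}\le x^r_v\qquad\text{and}\qquad a_v\le a_u+c_{vu}.
\end{equation}
As $c'\ge c$, the value $x^{r'}_u$ is low for $u$.

If the claim fails, we start at a low coordinate of $x^T$ and repeat this step to obtain a walk. By the second inequality in~\eqref{eq:low}, every simple cycle formed by edges of the walk has $c$-weight at least $0$. By assumption this weight is positive, so the $c'$-weight is at least $1/q$. By the first inequality, the value therefore drops by at least $1/q$ between two visits to the same vertex. So the walk visits each vertex at most $4Lq+1$ times.

Hence the walk is finite and makes at most $T$ visits to lazy vertices. But it can stop only at a lazy vertex with $r=0$, and this takes $T+1$ visits to lazy vertices. This is a contradiction.

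\textbf{Claim 2.} $x^T\le a+\tau+L$.

Suppose that $v$ holds a high value $\xi$ at some time. Since $\xi>a_v+\tau\ge y_v-2L$, this value was assigned by a lift. So $\xi=g_v(x)\le f'_v(x)$, where $x$ is the vector just before that lift. In particular, $0\le a_v<\xi\le D$. Removing the clipping gives
\[
\xi\le\opt_{(v,u)\in E}(x_u+c'_{vu})\qquad\text{and}\qquad a_v\ge\opt_{(v,u)\in E}(a_u+c_{vu}).
\]
If $\opt=\max$, let $u$ attain the first optimum. If $\opt=\min$, let $u$ attain the second. Define the \emph{gain} of the edge as $\gamma_{vu}=c'_{vu}+a_u-a_v$. Then
\[
\xi-a_v\le x_u-a_u+\gamma_{vu}\qquad\text{and}\qquad\gamma_{vu}\le\delta.
\]

Start at a high coordinate $x^T_v$, and repeat this step as long as the value is high. Each step goes strictly back in time, so we obtain a finite walk. Its last value is not high, so $x^T_v-a_v-\tau$ is at most its total gain. Lazy vertices are lifted at only $T$ points in time. Hence at most $T$ edges of the walk, counted with multiplicity, leave a lazy vertex. Call these edges lazy.

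Decompose the walk into simple cycles and one simple path. The tail of every edge held a high value, so each piece has at most $\kappa$ edges that are not lazy. The gain of a cycle equals its $c'$-weight, which is a multiple of $1/q$. A cycle with fewer than $Q$ edges has gain less than $1/q$, so its gain is at most $0$. In a cycle with at least $Q\ge2\kappa$ edges, at least half of the edges are lazy. These long cycles and the path thus have at most $2T+\kappa$ edges together. The total gain is at most
\[
(2T+\kappa)\,\delta\le\frac{\kappa(8Lq+3)}{11\kappa q}\le L.
\]

By the two claims and $L\ge1$, the rounded vector is within distance $\tau+L=t-L$ of $a$. By Observation~\ref{obs:clip}, so is the output.
\end{proof}

\subsection{Values and Strategies}
A \emph{candidate} is a fraction in $[-W,W]$ with denominator at most $n$. By (F2), every value is a candidate. Distinct candidates differ by at least $1/n^2$.

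\begin{lemma}\label{lem:threshold}
Given a game graph with at most $n$ vertices and a candidate $\nu$, we can compute $\{v:\val(v)\ge\nu\}$ in $O(mn(nW)^\theta)$ time. If all vertices have value $\nu$, we can compute an optimal positional strategy for Alice in the same time.
\end{lemma}
\begin{proof}
Let $\lambda=\nu-1/(2n^2)$. No simple cycle has its mean in $[\lambda,\nu)$. The weights $w-\lambda$ lie in $[-3W,3W]$. Their game map, with $D=6nW$, satisfies the assumptions of Lemma~\ref{lem:denominator}. Let $a$ be its least fixed point. We apply Theorem~\ref{thm:accel}(b) with $B=m$, starting from the zero vector. This gives an integer vector $y$ with $\norm{a-y}\le1$ in the stated time. By (F2) and Lemma~\ref{lem:trunc}, we have $\val(v)\ge\nu$ if and only if $y_v\le3(n-1)W+1$.

Now suppose that all values equal $\nu$. Let $e_\lambda$ and $e_\nu$ be the minimum initial energies for the weights $w-\lambda$ and $w-\nu$. Both are finite, and $a=e_\lambda\le e_\nu$. Fix Alice's strategy from (F1) for $w-\lambda$. Every simple cycle that it allows has mean at least $\lambda$, and hence at least $\nu$. So the energy that this strategy needs for $w-\nu$ is determined by simple paths. This gives $e_\nu\le e_\lambda+n(\nu-\lambda)\le e_\lambda+1$.

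Thus $e_\nu$ lies in $[y-2,y+2]$. By Lemmas~\ref{lem:lift}--\ref{lem:trunc}, value iteration in this box for the game map of $w-\nu$ computes $e_\nu$ in $O(mn)$ time. The strategy from (F1) for $w-\nu$ guarantees a mean payoff of at least $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mpg}]
We sort the candidates in $[0,1)$ in $O(n^2\log n)$ time. Adding integer parts gives access to all $O(n^2W)$ candidates by rank. We apply Lemma~\ref{lem:threshold} to the median candidate $\nu$. We then recurse on the games induced by $\{v:\val(v)\ge\nu\}$ and $\{v:\val(v)<\nu\}$, each with its half of the candidates, and skip empty games. There are $O(\log(nW))$ levels, and the games on one level are disjoint. This gives all values in the stated time.

Next we apply the second part of Lemma~\ref{lem:threshold} to every value class. Under the combined strategy, Alice never changes the value of the current vertex. By (F3), Bob cannot decrease it. So every play eventually stays in one class whose value is at least that of the starting vertex, and the strategy is optimal. Exchanging the players and negating the weights gives an optimal strategy for Bob.
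\end{proof}

\section{Game Graphs Without Negative Cycles}\label{sec:noneg}
We reduce this case to one single-source shortest paths computation and $O(m+n\log n)$ further work. In a graph without negative cycles, the Las Vegas algorithm of Bringmann, Cassis, and Fischer~\cite{BCF23} computes single-source distances in $O(m\log^2n\log(nW)\log\log n)$ time with high probability.

\begin{proof}[Proof of Theorem~\ref{thm:noneg}]
Add a source with an edge of weight zero to every vertex, and let $\pi$ be the distance from this source. Then $w_\pi(v,u)=w(v,u)+\pi(v)-\pi(u)$ is nonnegative. Define
\[
H_v(h)=\begin{cases}
\min\bigl\{\pi(v),\ \max_{(v,u)\in E}(h(u)+w_\pi(v,u))\bigr\}&\text{if $v$ belongs to Alice,}\\
\min\bigl\{\pi(v),\ \min_{(v,u)\in E}(h(u)+w_\pi(v,u))\bigr\}&\text{if $v$ belongs to Bob.}
\end{cases}
\]
A finite function $e$ is a progress measure if and only if $h=\pi-e$ satisfies $h\le H(h)$. The constant function $\min_v\pi(v)$ satisfies this inequality. By (F1), $e^*$ is finite and $h^*=\pi-e^*$ is the greatest solution.

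The algorithm starts with $h\equiv\infty$. While some vertex has $h(v)=\infty$, it picks such a vertex with the least key $H_v(h)$, and \emph{settles} it by setting $h(v)\gets H_v(h)$. It returns $\pi-h$.

\textit{Correctness.}
By monotonicity, $h\ge h^*$ at all times. Since $w_\pi\ge0$, settling $v$ leaves the keys of all unsettled vertices at least $h(v)$. So the vertices are settled in nondecreasing order of $h$. Any term of $H_v$ that changes after $v$ is picked therefore stays at least $h(v)$. Hence the final function satisfies $h\le H(h)$, which gives $h\le h^*$.

\textit{Running time.}
When a vertex is settled, we scan its incoming edges. The key of a vertex of Bob is updated at once. For a vertex of Alice we count the unsettled successors, and update its key when none is left. With a Fibonacci heap, this takes $O(m+n\log n)$ time.
\end{proof}

\section{Conclusion}
We have shown that the running times of value iteration for energy games and mean-payoff games are not optimal, even for bounded weights. Both improvements follow from Theorem~\ref{thm:accel}, which needs only a step whose cost is proportional to the number of wrong predictions.

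The saving in the exponent is small and the constant factors are large. We have not optimized the parameters of Algorithm~\ref{alg:step}, but we expect that a much larger saving needs a new idea. Two goals remain beyond our results. One is an $O(mn^{1-\epsilon}W)$ bound for energy games on sparse graphs. The other is a running time that is a polynomial of low degree in $n$ and $\log W$.

\appendix
\section{Missing Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
We maintain $g(x)$ with the counters of~\cite{BCD11}. Write $\beta_i$ for the upper end of the interval of $i$ in $g$. Each $x_i$ and each $g_i(x)$ only increases, and does so at most $q\Delta$ times. When $x_j$ increases, we inspect the terms that refer to $j$. For a max variable $i$, we update $g_i(x)$ in constant time per inspected term. For a min variable $i$ with $g_i(x)<\beta_i$, we keep the number of its terms that are at most $g_i(x)$. When this number reaches zero, $g_i(x)$ increases, and we rescan the terms of $i$.

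So each term is inspected $O(1+q\Delta)$ times. Every lift of $i$ after the first follows an increase of $g_i(x)$, and can be charged to the inspection that caused it. For simultaneous lifts, we read all new values before writing any of them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:box}]
We have $\lo\le a+\tau$ and $f(a+\tau)\le a+\tau$. So value iteration never exceeds $a+\tau$, and $x\le a+\tau$.

For the other direction, let $z=\min\{a,x+\tau\}$. Then $f(z)\le f(a)=a$. Suppose that $x_i+\tau<a_i$. Then $x_i<\hi_i$, so $f_i(x)\le x_i$. This gives $f_i(z)\le f_i(x+\tau)\le x_i+\tau$. Hence $f(z)\le z$, which implies $a\le z\le x+\tau$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trunc}]
By (F1), the vector $z=\min\{e^*,2nW\}$ satisfies $F(z)\le z$. So $a\le e^*$.

Consider the $n+1$ intervals $(jW,(j+1)W]$ for $j=n-1,\dots,2n-1$. One of them, say $(h,h+W]$, contains no coordinate of $a$. Let $e(v)=a_v$ if $a_v\le h$, and $e(v)=\infty$ otherwise. If $a_v\le h$, then $a_v<2nW$, so $a_v\ge\opt_{(v,u)\in E}(a_u-w(v,u))$. Every successor $u$ with $a_u-w(v,u)\le a_v$ has $a_u\le h+W$, and hence $a_u\le h$. So $e$ is a progress measure, and $a\le e^*\le e$.

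If $e^*(v)$ is finite, then $a_v\le(n-1)W\le h$, so $a_v=e(v)=e^*(v)$. Otherwise $e(v)=\infty$, so $a_v>h+W\ge nW$.
\end{proof}

\end{document}
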